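\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{define}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\intr}{int}

\title{Mapping $n^d$ grid points onto a cube takes a polylogarithmic Lipschitz constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
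\maketitle

\begin{abstract}
Let $C_n$ be the least $L$ such that every $n^d$-element subset of $\Z^d$ admits an $L$-Lipschitz bijection onto $\{1,\ldots,n\}^d$. Answering a question of Feige, Dymond, Kalu\v za and Kopeck\'a showed that $C_n$ is unbounded for $d\geq2$. We prove that, up to constant factors, $C_n$ lies between $(\log n/\log\log n)^{1/(3d)}$ and $(\log n)^{1/d}$. This establishes the polylogarithmic growth conjectured by Dymond, but leaves the exact exponent open. The lower bound comes from a set with holes which a Lipschitz mapping cannot close without folding. The upper bound comes from wrapping the given set randomly around a torus.
\end{abstract}

\section{Introduction}

This paper treats the quantitative form of a question of Feige. Fix $d\geq 2$. For a set $S\subset\Z^d$ with $n^d$ elements, let $L_S$ be the least Lipschitz constant of a bijection $S\to\{1,\ldots,n\}^d$. The \emph{Feige sequence} is
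\[
C_n:=\sup\{L_S\colon S\subset\Z^d,\ \#S=n^d\},\qquad n\in\N .
\]
Motivated by the graph bandwidth problem, Feige asked whether this sequence is bounded when $d=2$; see \cite[Question~2.12]{Mat}. Dymond, Kalu\v za and Kopeck\'a \cite[Theorem~1.2]{DKK} proved that it is unbounded for every $d\geq2$. Their proof passes to a limit and gives no rate, and they raised the next question.

\begin{quest}
At what rate does $C_n$ grow?
\end{quest}

As far as we know, the only estimate available so far has been the trivial one, $C_n\leq\sqrt d\,n$. Two results have pointed to a logarithmic scale. Dymond and Kalu\v za \cite{DK} found densities which cannot be realised by a homeomorphism having, together with its inverse, modulus of continuity $t(\log\frac1t)^{\alpha}$ for a small $\alpha>0$. They proposed this as a route to lower bounds on $C_n$. Dymond \cite{Dym} proved that a \emph{random} $n^d$-element subset $S$ of a somewhat larger cubic grid satisfies $L_S=O((\log n)^q)$ with high probability, whenever $q\geq1$ and $q>3/d$. He conjectured polylogarithmic upper and lower bounds for $C_n$. We prove both.

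\begin{thm}\label{thm:main}
For every $d\geq2$ there are constants $c,C>0$ such that
\[
c\left(\frac{\log n}{\log\log n}\right)^{\frac1{3d}}\leq C_n\leq C(\log n)^{\frac1d}\qquad\text{for all }n\geq3 .
\]
\end{thm}

In particular $C_n\to\infty$, and $\log C_n$ has the exact order $\log\log n$. The upper bound holds for every set and is smaller than the bound previously known for random sets. We do not determine the exponent: the two exponents in Theorem~\ref{thm:main} differ by a factor of three.

As in the work of Burago and Kleiner \cite{BK}, McMullen \cite{McM} and in \cite{DKK}, we argue mostly with Lipschitz mappings of $\R^d$ and the measures they push forward. Those papers use densities which are bounded away from zero. We use instead the indicator function of a set, and find that its pushforward cannot even be comparable to Lebesgue measure.

\begin{thm}\label{thm:nonreal}
For every sufficiently large $M\in\N$ there are an integer $q$ with $M\leq q\leq\exp(CM^3\log M)$ and a union $E\subseteq[0,1]^d$ of cubes of the grid of side $1/q$, with $\leb(E)\geq\frac12$, such that no $1$-Lipschitz mapping $F\colon\R^d\to\R^d$ has both of the following properties.
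\begin{enumerate}[(a)]
\item $\leb(E\cap F^{-1}(B))\leq M\leb(B)$ for every ball $B$ of radius at least $q^{-2}$.
\item $\leb(E\cap F^{-1}(B))\geq M^{-1}\leb(B)$ for every ball $B$ with centre in $F([0,1]^d)$ and radius in $[q^{-2},M^{-1}]$.
\end{enumerate}
\end{thm}

The proof counts \emph{sheets}, that is, open sets which $F$ maps over a given ball with non-zero degree. We construct a set with holes on which any mapping satisfying (a) either folds or has a sheet inside a hole. A fold raises the number of sheets. A sheet inside a hole carries almost no mass, so (b) provides another part of $E$ on which to repeat the argument. In this way we collect $2M$ disjoint sheets over one ball. A very sparse `dust' of small cubes, which is also included in $E$, then lets us replace them by sheets lying inside $E$. This contradicts (a).

The upper bound rests on the following counterpart, which says that any set can be spread evenly over a cube, up to an exponentially small displacement.

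\begin{thm}\label{thm:real}
Let $E\subset\R^d$ be compact with $\leb(E)=1$ and let $K\in\N$. Then there is a mapping $F\colon\R^d\to[0,1]^d$ with $\lip(F)\leq CK^{1/d}$ such that every compact set $A\subseteq E$ satisfies
\[
\leb(A)\leq\leb\bigl(\{y\in[0,1]^d\colon \dist(y,F(A))\leq C2^{-K/d}\}\bigr).
\]
\end{thm}

Following Dymond \cite{Dym}, we flatten a density by the dyadic construction of Rivi\`ere and Ye \cite{RY} and return to the lattice by Hall's marriage theorem, a device also used in \cite{McM}. The new step is a random mapping which turns an arbitrary set into a density that can be flattened with a bounded Lipschitz constant.

\subsection*{Structure of the paper.}
Section~\ref{s:sheets} develops the tools for finding sheets. The set with holes is built in Section~\ref{s:holes} and used in Section~\ref{s:nonreal} to prove Theorem~\ref{thm:nonreal}. Section~\ref{s:real} contains the proof of Theorem~\ref{thm:real} and does not depend on the preceding sections. Theorem~\ref{thm:main} is deduced in Section~\ref{s:feige}. Four routine lemmas are proved in the appendices.

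\subsection*{Notation.}
\paragraph{Constants.} The letters $c$ and $C$ denote positive constants which depend only on $d$ and may change from line to line. Constants $\kappa_0,\kappa_1,\ldots$ also depend only on $d$, but keep their values. `Large' means larger than a threshold depending only on $d$.

\paragraph{Sets and measures.} We put $[n]=\{1,\ldots,n\}$ and $I=[0,1]$. Lebesgue measure is $\leb$, cardinality is $\#$ and the Euclidean norm is $|\cdot|$. Balls $B(x,r)$ are open, and $\overline B(A,r)$ is the closed $r$-neighbourhood of a set $A$. Unless stated otherwise, cubes and boxes are closed and may have any orientation. The family of cubes $\lambda(z+I^d)$, $z\in\Z^d$, is denoted by $\Q_\lambda$.

\paragraph{Mappings.} We write $\lip(F)$ for the Lipschitz constant, $\jac(F)=\det DF$ for the Jacobian and $F^{(i)}$ for the co-ordinate functions of $F$. By Kirszbraun's theorem \cite[2.10.43]{Fed}, a Lipschitz mapping from a subset of $\R^d$ to $\R^d$ extends to $\R^d$ with the same Lipschitz constant.

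\section{Sheets of Lipschitz mappings.}\label{s:sheets}

Throughout this section $F\colon\R^d\to\R^d$ is $1$-Lipschitz and $M\geq1$. The results here take the place of the bilipschitz decomposition in \cite[Section~2]{DKK}, which is also proved using the topological degree.

\paragraph{Topological degree.} Let $U\subset\R^d$ be bounded and open. The degree $\deg(F,U,y)$ is defined and locally constant for $y\notin F(\partial U)$. It vanishes outside $F(\overline U)$, is additive in $U$ and is invariant under homotopies which keep the image of $\partial U$ away from $y$; see \cite{Deim}. At almost every such $y$ it is the sum of the signs of $\jac(F)$ over the preimages of $y$ in $U$. Hence the area formula gives
\begin{equation}\label{eq:area}
\int_U(\phi\circ F)\jac(F)\,d\leb=\int\phi(y)\deg(F,U,y)\,dy
\end{equation}
for every bounded Borel function $\phi$ vanishing a.e.\ on $F(\partial U)$. All of this holds for any Lipschitz mapping $\overline U\to\R^d$ in place of $F$.

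\begin{define}
A bounded open set $U$ is a \emph{sheet over} a ball $B$ if $F(\partial U)\cap B=\emptyset$ and $\deg(F,U,\cdot)\neq0$ on $B$. We say that $F$ is \emph{$(M,\tau)$-regular on} a measurable set $A$ if $\leb(A\cap F^{-1}(B))\leq M\leb(B)$ for every ball $B$ of radius at least $\tau$.
\end{define}

The second notion is a coarse form of the Lipschitz regularity of David and Semmes \cite{DS}.

\begin{obs}\label{o:sheet}
Let $U$ be a sheet over a ball $B$ of radius $r$.
\begin{enumerate}[(i)]
\item $B\subseteq F(U)$, and $U$ is a sheet over every ball contained in $B$.
\item A connected subset of $F^{-1}(B)$ which meets $U$ is contained in $U$.
\item $U\cap F^{-1}(B)$ contains a ball of radius $r$.
\end{enumerate}
\end{obs}
\begin{proof}
Part (i) is immediate, and (ii) holds because $F^{-1}(B)$ misses $\partial U$. For (iii), apply (ii) to $B(x,r)$, where $x\in U$ is a preimage of the centre of $B$.
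\end{proof}

\begin{obs}\label{o:fill}
Let $F$ be $(M,\tau)$-regular on $E$. Let $A$ be a finite union of non-overlapping cubes of side at most $\tau$, each having at least half of its measure in $E$. Then $F$ is $(\kappa_0M,\tau)$-regular on $A$, where $\kappa_0:=2(1+d)^d$.
\end{obs}
\begin{proof}
For $r\geq\tau$, each of the cubes which meets $F^{-1}(B(y,r))$ lies in $F^{-1}(B(y,(1+d)r))$.
\end{proof}

\begin{lemma}\label{l:diam}
Let $F$ be $(M,\tau)$-regular on a box $P$ whose sides are at least $r\geq\tau$. Then every connected subset $\Gamma$ of $P\cap F^{-1}(B(y,r))$ has diameter at most $CMr$.
\end{lemma}
\begin{proof}
Being connected, $\Gamma$ contains at least $\diam(\Gamma)/(4r)$ points at mutual distances at least $2r$. The balls of radius $r$ around them are disjoint and are mapped into $B(y,2r)$. Each of them meets $P$ in a set of measure at least $cr^d$, so there are at most $CM$ of them.
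\end{proof}

The next lemma is a quantitative analogue of the existence of stable values for mappings of bounded multiplicity, which is due to Bonk and Kleiner \cite[Section~3]{BoK}. We use the classical nerve construction of dimension theory.

\begin{lemma}\label{l:exist}
There is $\kappa_1$ with the following property. If $F$ is $(M,\tau)$-regular on a cube $Q$ of side at least $\kappa_1M\tau$, then $\intr Q$ contains a sheet over a ball of radius $\tau$.
\end{lemma}
\begin{proof}
The functions $\phi_v(y)=\prod_{i}\max\{0,1-|y_i-v_i|/(2\tau)\}$, $v\in2\tau\Z^d$, form a partition of unity. By Lemma~\ref{l:diam}, the components of the sets $\{x\in Q\colon\phi_v(F(x))>0\}$ have diameter at most $D:=CM\tau$. Let $x_0$ be the centre of $Q$. We take $\kappa_1$ so large that $\overline B(x_0,4D)\subset\intr Q$.

Choose a point in each of these components. If $\phi_v(F(x))>0$, let $a_v(x)$ be the point chosen in the corresponding component containing $x$; otherwise put $a_v(x)=x_0$. Define
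\[
\Psi(x)=\sum_v\phi_v(F(x))\,a_v(x),\qquad x\in Q .
\]
If $a_v(x)\neq a_v(x')$, then $\phi_v\circ F$ has a zero on the segment $[x,x']$. It follows that $\Psi$ is Lipschitz. Also $|\Psi(x)-x|\leq D$, so $\Psi$ has degree one on $B(x_0,D)$. Writing $\chi$ for the indicator function of this ball, we get from \eqref{eq:area} that
\begin{equation}\label{eq:psi}
\int_Q(\chi\circ\Psi)\jac(\Psi)\,d\leb>0 .
\end{equation}

The cube $Q$ is a countable union of Borel sets on each of which $\Psi=H\circ F$ for some polynomial mapping $H$. On such a set $\jac(\Psi)=(\jac(H)\circ F)\jac(F)$ a.e. Since $\jac(F)=0$ a.e.\ on the preimage of a null set, the preimage of the faces of the cubes in $\Q_{2\tau}$ contributes nothing to \eqref{eq:psi}. Hence there are a cube $Z\in\Q_{2\tau}$ and a component $V$ of $\intr Q\cap F^{-1}(\intr Z)$ whose contribution is not zero.

The set $V$ meets $B(x_0,2D)$ and has diameter at most $D$. Therefore $\overline V\subset\intr Q$ and $F(\partial V)\subseteq\partial Z$. Moreover, each $a_v$ is constant on $V$, so a single $H$ serves on all of $V$. If $\delta$ is the value of $\deg(F,V,\cdot)$ on $\intr Z$, then \eqref{eq:area} yields
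\[
0\neq\int_V(\chi\circ\Psi)\jac(\Psi)\,d\leb=\delta\int_Z(\chi\circ H)\jac(H)\,d\leb .
\]
Thus $V$ is a sheet over the ball inscribed in $Z$.
\end{proof}

We need two consequences of Stokes' theorem, which are verified in Appendix~\ref{a:sheets}.

\begin{lemma}\label{l:null}
Let $1\leq m\leq d$, let $P\subset\R^m$ be a box with sides at most $w$, and let $u,v\colon P\to\R^m$ be $1$-Lipschitz. Then
$\left|\int_P\jac(u)-\int_P\jac(v)\right|\leq Cw^{m-1}\|u-v\|_\infty$.
\end{lemma}

\begin{lemma}\label{l:bv}
Let $P\subset\R^d$ be a box with sides at most $w$, let $0<h\leq w$ and put $X=\overline B(F(\partial P),h)$. Then
\[
\leb(X)+\int_X|\deg(F,\intr P,y)|\,dy\leq C(h/w)^{1/d}w^d .
\]
\end{lemma}

We can now show that, in the absence of folds, the Jacobian of a regular mapping cannot have a small integral.

\begin{prop}\label{p:fold}
Let $M$ be large and $\Lambda=M^2$. Let $P$ be a box with sides $w/\Lambda,w,\ldots,w$, put $\tau=\Lambda^{-3d}w$, and let $F$ be $(\kappa_0M,\tau)$-regular on $P$. Then either $\intr P$ contains two disjoint sheets over one ball of radius $\tau$, or
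\[
\left|\int_P\jac(F)\,d\leb\right|\geq\frac{c}{M}\leb(P).
\]
\end{prop}
\begin{proof}
Suppose that the first alternative fails. Put $t=\Lambda\tau$ and $h=\Lambda^2\tau\leq\Lambda^{-2d}w$. The box $P^-=\{x\in P\colon\dist(x,\partial P)\geq h\}$ has measure at least $\leb(P)/2$. For $x\in P^-$ let $U_x$ be the component of $\intr P\cap F^{-1}(B(F(x),t))$ containing $x$. It contains $B(x,t)$, and by Lemma~\ref{l:diam} its diameter is at most $CMt<h$. Hence $\overline{U_x}\subset\intr P$, the set $F(\partial U_x)$ misses $B(F(x),t)$, and $\deg(F,U_x,\cdot)$ has a constant value $\delta(x)$ on this ball.

Let $x,x'\in P^-$ with $|x-x'|\leq t/4$. By Lemma~\ref{l:exist}, the ball $B(x,t/4)$ contains a sheet $V$ over a ball $B$ of radius $\tau$. Then $V\subseteq U_x\cap U_{x'}$ and $B\subseteq B(F(x),t)\cap B(F(x'),t)$. By assumption, neither $U_x\setminus\overline V$ nor $U_{x'}\setminus\overline V$ is a sheet over $B$, so both have degree zero there. By additivity, $\delta(x)$ and $\delta(x')$ both equal the degree of $V$ over $B$. As $P^-$ is connected, $\delta$ is a non-zero constant.

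Let $X=\overline B(F(\partial P),h)$ and $y\in F(P)\setminus X$. All preimages $x\in P$ of $y$ lie in $P^-$, and their sets $U_x$ form a finite family of components of one open set. Thus $\deg(F,\intr P,y)$ is a positive integer multiple of $\delta$. By \eqref{eq:area} and Lemma~\ref{l:bv},
\[
\left|\int_P\jac(F)\,d\leb\right|\geq\leb(F(P))-C\Lambda^{-2}w^d=\leb(F(P))-\frac{C}{M^2}\leb(P).
\]
Finally, let $Y$ be a maximal $2t$-separated subset of $F(P^-)$. The balls $B(y,t)$, $y\in Y$, are disjoint, and they lie in $F(P)$ because $\delta\neq0$. The preimages of the balls $B(y,3t)$ cover $P^-$. Regularity now gives $\leb(P)/2\leq3^d\kappa_0M\leb(F(P))$, and the result follows.
\end{proof}

\section{Holes which cannot be closed without folding.}\label{s:holes}

This section is devoted to the following statement.

\begin{prop}\label{p:holes}
For every large even $M$ there are an integer $p$ with $M^2\leq p\leq\exp(CM\log M)$ and a union $G\subseteq I^d$ of cubes from $\Q_{1/p}$, with $\leb(G)\geq1-M^{-2}$, having the following property. If a $1$-Lipschitz mapping $F\colon\R^d\to\R^d$ is $(M,1/p)$-regular on $G$, then there is a ball $B$ of radius $p^{-2}$ such that at least one of these statements holds:
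\begin{enumerate}
\item $(0,1)^d$ contains two disjoint sheets over $B$.
\item $(0,1)^d\setminus G$ contains a sheet over $B$.
\end{enumerate}
\end{prop}

We use the idea of Burago and Kleiner \cite{BK} and McMullen \cite{McM} that a mapping is nearly affine along a segment which it stretches almost maximally; see also \cite[Lemma~3.1]{DKK} and, for Jacobians of non-injective mappings, Tak\'a\v c \cite{Tak}. We maximise the stretch over all directions and compare thin slabs perpendicular to the segment. This makes the error in the Jacobian linear in the loss of stretch, so that $O(M)$ levels suffice.

\paragraph{Lines and cubes.} Let $\kappa_2\in\N$ be a constant to be fixed later, let $M\geq\kappa_2$ be large and even, and put
\[
\Lambda=M^2,\qquad T=\kappa_2M\leq\Lambda,\qquad r_k=\Lambda^{-7dk},\qquad w_k=\Lambda^{-4d}r_k,\qquad p=1/r_{T+2}.
\]
For $k\in[T]$, a \emph{$k$-line} is a line through two distinct points of $(r_k/\Lambda)\Z^d$ at distance at most $3r_k$. Along each $k$-line we fix a two-sided infinite row of cubes of side $w_k$, centred on the line and placed face to face. These are its \emph{$k$-cubes}. A $k$-cube is \emph{selected} if it lies in $(0,1)^d$ and meets no $k$-cube of another $k$-line. The next lemma is a simple count, carried out in Appendix~\ref{a:holes}.

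\begin{lemma}\label{l:lines}
Let $k\in[T]$.
\begin{enumerate}[(i)]
\item Consider a segment of a $k$-line with length in $[r_k/2,3r_k]$. At least half of the $k$-cubes of this line which meet the segment meet no $k$-cube of another $k$-line.
\item The $\sqrt d\,w_k$-neighbourhood of the union of the $k$-lines occupies at most a fraction $\Lambda^{-3}$ of any cube whose side is a multiple of $r_k$.
\end{enumerate}
\end{lemma}

\paragraph{The set $G$.} Paint $I^d$ black. For $k=1,\ldots,T$ in turn, cut each selected $k$-cube, perpendicularly to its line, into $\Lambda$ congruent \emph{$k$-slabs}. Paint these alternately black and white, covering the earlier paint. We call a slab black or white according to the colour it receives at this moment. Let $G$ be the union of the cubes of $\Q_{1/p}$ in $I^d$ whose centres are black at the end.

A cube of $\Q_{1/p}$ which meets an $l$-cube lies within distance $\sqrt d\,w_l$ of an $l$-line. So Lemma~\ref{l:lines}(ii) gives $\leb(G)\geq1-T\Lambda^{-3}\geq1-M^{-2}$. Next, each $k$-slab is tiled by cubes $Z$ of side $r_{k+1}$. The cubes of $\Q_{1/p}$ which meet $\partial Z$, or an $l$-cube with $l>k$, cover at most a fraction $C/(pr_{k+1})+T\Lambda^{-3}\leq1/\Lambda$ of $Z$. Hence:
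\begin{itemize}
\item[($*$)] All but a fraction $1/\Lambda$ of $Z$ is filled by cubes of $\Q_{1/p}$ which lie in $Z$ and whose centres keep the colour of the slab.
\end{itemize}

\begin{lemma}\label{l:slabs}
For every $1$-Lipschitz mapping $F\colon\R^d\to\R^d$ there are $k\in[T]$, a black $k$-slab $P$ and a white $k$-slab $P'$ such that
\[
\left|\int_P\jac(F)\,d\leb-\int_{P'}\jac(F)\,d\leb\right|\leq\frac CT\leb(P).
\]
The constant $C$ does not depend on the choice of $\kappa_2$.
\end{lemma}
\begin{proof}
For $k\in[T+1]$ let $\Omega_k=[r_k,1-r_k]^d$ and
\[
\lambda_k=\max\left\{\frac{|F(x)-F(x')|}{|x-x'|}\colon x,x'\in\Omega_k,\ |x-x'|\geq r_k\right\}.
\]
This sequence is non-decreasing and lies in $[0,1]$. So there is $k\in[T]$ with $\lambda:=\lambda_{k+1}\leq\lambda_k+1/T$. Write $r=r_k$ and $w=w_k$. The restriction of $F$ to a maximal $r_{k+1}$-separated subset of $\Omega_{k+1}$ is $\lambda$-Lipschitz. Let $\widetilde F$ be a $\lambda$-Lipschitz extension of it to $\R^d$. Then $|F-\widetilde F|\leq2r_{k+1}$ on $\Omega_{k+1}$.

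By subdividing a segment, we see that $\lambda_k$ is attained by a pair of points at distance in $[r,2r]$. Move these points to nearest points $a,b$ of $(r/\Lambda)\Z^d\cap\Omega_k$. Then
\[
r/2\leq|b-a|\leq3r,\qquad|F(b)-F(a)|\geq(\lambda_k-C/\Lambda)|b-a| .
\]
The line through $a$ and $b$ is a $k$-line. Those of its $k$-cubes which meet $[a,b]$ form a box $R\subseteq\Omega_{k+1}$. Rotate the co-ordinates in the domain and in the range so that $b-a$ and $F(b)-F(a)$ are non-negative multiples of the first basis vector.

Each segment crossing $R$ in the first co-ordinate direction has its endpoints within distance $\sqrt d\,w$ of $a$ and $b$. So the average of $\partial_1\widetilde F^{(1)}$ over it is at least $\lambda_k-C/\Lambda$. Since $T\leq\Lambda$, the non-negative function
\[
\varepsilon:=\lambda-\partial_1\widetilde F^{(1)}
\]
has average at most $C/T$ over $R$. By Lemma~\ref{l:lines}(i), at least half of $R$ consists of selected cubes, and these are tiled by pairs of adjacent slabs. Hence there is such a pair, with $P$ black and $P'$ white, for which
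\begin{equation}\label{eq:deficit}
\int_{P\cup P'}\varepsilon\,d\leb\leq\frac CT\leb(P).
\end{equation}

The rows and columns of $D\widetilde F$ have length at most $\lambda\leq1$. So every off-diagonal entry of the first row or column has square at most $\lambda^2-(\lambda-\varepsilon)^2\leq2\varepsilon$. Each term in the expansion of the determinant contains either $\partial_1\widetilde F^{(1)}$ or two such entries. Consequently
\begin{equation}\label{eq:minor}
|\jac(\widetilde F)-\lambda J|\leq C\varepsilon\quad\text{a.e.},\qquad\text{where }J:=\det\bigl(\partial_j\widetilde F^{(i)}\bigr)_{2\leq i,j\leq d}.
\end{equation}
The slab $P'$ is a translate of $P$ by $w/\Lambda$ along the first axis. Apply Lemma~\ref{l:null}, with $m=d-1$, to the restrictions of $(\widetilde F^{(2)},\ldots,\widetilde F^{(d)})$ to corresponding cross-sections of $P$ and $P'$. Integrating in the first variable gives $|\int_PJ-\int_{P'}J|\leq C\leb(P)/\Lambda$. Together with \eqref{eq:deficit} and \eqref{eq:minor}, this proves the required inequality for $\widetilde F$. By Lemma~\ref{l:null} with $m=d$, passing from $\widetilde F$ to $F$ changes each of the two integrals by at most $Cw^{d-1}r_{k+1}\leq C\leb(P)/\Lambda$.
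\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:holes}]
The bounds on $p$ follow from $p=M^{14d(T+2)}$, and we have already estimated $\leb(G)$. Let $F$ be as in the statement and take $k$, $P$, $P'$ from Lemma~\ref{l:slabs}. By ($*$) and Observation~\ref{o:fill}, $F$ is $(\kappa_0M,r_{k+1})$-regular on $P$. Since $r_{k+1}=\Lambda^{-3d}w_k$, Proposition~\ref{p:fold} applies to $P$. Its first alternative gives statement~1.

Otherwise $|\int_P\jac(F)|\geq c\leb(P)/M$. We fix $\kappa_2$ so large that the error in Lemma~\ref{l:slabs} is at most half of this bound. Then $|\int_{P'}\jac(F)|\geq c\leb(P')/(2M)$. By ($*$) and $|\jac(F)|\leq1$, there is a cube $Q\in\Q_{1/p}$ in $P'$, with a white centre, such that
\[
\left|\int\deg(F,\intr Q,y)\,dy\right|=\left|\int_Q\jac(F)\,d\leb\right|\geq\frac{c}{4M}\leb(Q).
\]
By Lemma~\ref{l:bv}, the set $\overline B(F(\partial Q),p^{-2})$ contributes at most $Cp^{-1/d}\leb(Q)\leq CM^{-2}\leb(Q)$ to the first integral. So the degree is non-zero at some point $y$ outside this set. Thus $\intr Q$ is a sheet over $B(y,p^{-2})$, and it is disjoint from $G$.
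\end{proof}

\section{Non-realisable sets.}\label{s:nonreal}

We now construct the set $E$ of Theorem~\ref{thm:nonreal}. Let $M$ be large, and let $G$ and $p$ be given by Proposition~\ref{p:holes} for the even number $\kappa_0M$.

\paragraph{Iterating the holes.} Put $E_0=I^d$. For $i\in[4M]$, obtain $E_i$ from $E_{i-1}$ by replacing each cube of $\Q_{p^{-3i}}$ in $E_{i-1}$ with the corresponding homothetic copy of $G$. Then $E_i\subseteq E_{i-1}$ is a union of cubes from $\Q_{p^{-3i-1}}$. Since $(1-M^{-2})^{4M}\geq\frac12$, each of these cubes has at least half of its measure in $E_{4M}$, and so does $I^d$.

\paragraph{Adding the dust.} Put $\rho_i=p^{-3i-2}$ and $\theta=\rho_{4M}$. For $j\in[2M]$ let $D_j$ be the union of the cubes
\[
z+\theta^{4j}I^d,\qquad z\in\theta^{4j-2}\Z^d\cap[0,1)^d ,
\]
so that $\leb(D_j)=\theta^{2d}$. We set
\[
E=E_{4M}\cup\bigcup_{j=1}^{2M}D_j,\qquad q=\theta^{-8M}.
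\]
The set $E$ is a union of cubes from $\Q_{1/q}$ and has measure at least $\frac12$. Moreover,
\begin{equation}\label{eq:q}
\log q=8M(12M+2)\log p\leq CM^3\log M .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:nonreal}]
Suppose that a $1$-Lipschitz mapping $F$ satisfies (a) and (b).

\begin{claim}\label{c:many}
For $i=0,\ldots,4M$ there are a ball $B_i$ of radius $\rho_i$ with centre in $F(I^d)$ and a family $\mathcal U_i$ of pairwise disjoint sheets over $B_i$, all contained in $(0,1)^d$, such that
\begin{equation}\label{eq:count}
\#\mathcal U_i+\#\{U\in\mathcal U_i\colon U\cap E_i=\emptyset\}\geq i .
\end{equation}
\end{claim}
\begin{proof}
We begin with $B_0=B(F(0),\rho_0)$ and $\mathcal U_0=\emptyset$. Let $B_{i-1}=B(y,\rho_{i-1})$ and $\mathcal U_{i-1}$ be given. By (b),
\[
\leb\bigl(E\cap F^{-1}(B(y,\rho_{i-1}/2))\bigr)\geq\frac{c\theta^d}{M}>2M\theta^{2d}=\sum_{j=1}^{2M}\leb(D_j).
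\]
So there is $x\in E_{i-1}$ with $|F(x)-y|<\rho_{i-1}/2$. Let $Q\subseteq E_{i-1}$ be a cube of $\Q_{p^{-3i}}$ containing $x$. Its side is $\rho_{i-1}/p$, whence $F(Q)\subseteq B_{i-1}$. By Observation~\ref{o:sheet}(ii), at most one member of $\mathcal U_{i-1}$ meets $Q$. We discard that member, if there is one. It meets $E_{i-1}$, so this lowers the count in \eqref{eq:count} by at most one.

By (a) and Observation~\ref{o:fill}, $F$ is $(\kappa_0M,p^{-3i-1})$-regular on the copy of $G$ in $Q$. After rescaling the domain and the range, Proposition~\ref{p:holes} provides a ball $B_i$ of radius $\rho_i$ and either two disjoint sheets over $B_i$ in $\intr Q$, or one sheet over $B_i$ in $\intr Q\setminus E_i$. In both cases, adding the new sheets raises the count by at least two. Since $B_i\subseteq F(Q)\subseteq B_{i-1}$, the sheets we kept are sheets over $B_i$. Those of them which miss $E_{i-1}$ also miss $E_i$. This proves \eqref{eq:count}.
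\end{proof}

For $i=4M$, Claim~\ref{c:many} gives pairwise disjoint sheets $U_1,\ldots,U_{2M}\subseteq(0,1)^d$ over a ball $B_0'$ of radius $\theta$. We move them into the dust one at a time.

\begin{claim}
There are balls $B'_0\supseteq B'_1\supseteq\dots\supseteq B'_{2M}$ such that, for $j\in[2M]$, the ball $B'_j$ has radius $\theta^{4j+1}$ and $U_j\cap D_j$ contains a sheet $V_j$ over $B_j'$.
\end{claim}
\begin{proof}
Let $B'_{j-1}$ be given. By Observation~\ref{o:sheet}, the set $U_j\cap F^{-1}(B'_{j-1})$ contains a ball of radius $\theta^{4j-3}$, and hence one of the cubes $Q$ forming $D_j$. As $Q\subseteq E$ and $\theta^{4j+1}\geq q^{-2}$, condition (a) shows that $F$ is $(M,\theta^{4j+1})$-regular on $Q$. The side $\theta^{4j}$ of $Q$ exceeds $\kappa_1M\theta^{4j+1}$. So Lemma~\ref{l:exist} gives a sheet $V_j\subseteq Q$ over a ball $B'_j$ of radius $\theta^{4j+1}$, and $B_j'\subseteq F(Q)\subseteq B'_{j-1}$.
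\end{proof}

The sets $V_1,\ldots,V_{2M}$ are pairwise disjoint subsets of $E$, and all are sheets over $B:=B'_{2M}$. Observation~\ref{o:sheet}(iii) yields $\leb(E\cap F^{-1}(B))\geq2M\leb(B)$. This contradicts (a).
\end{proof}

\section{Realisation by random mappings.}\label{s:real}

In this section we prove Theorem~\ref{thm:real}. Let $\mathcal D_0=\{[0,1)^d\}$. Obtain $\mathcal D_{k+1}$ by halving every half-open box of $\mathcal D_k$, using the co-ordinate directions in cyclic order. The $2^k$ boxes of $\mathcal D_k$ have sides within a factor of two of $s_k:=2^{-k/d}$. For a probability density $\sigma$ on $[0,1)^d$, let $\sigma_k(y)$ be its average over the box $R_k(y)\in\mathcal D_k$ containing $y$, and put
\[
V_K(\sigma)=\max_{y}\sum_{k=0}^{K-1}|\sigma_{k+1}(y)-\sigma_k(y)| .
\]

\paragraph{Flattening a density.} We use the following result of Rivi\`ere and Ye, in the form quoted in \cite[Section~3]{Dym}.

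\begin{lemma}[{\cite[Lemma~1]{RY}}]\label{l:RY}
For $|t|\leq\frac12$ there is a Lipschitz homeomorphism $\Phi$ of $I^d$ which fixes $\partial I^d$ pointwise, satisfies $\lip(\Phi-\operatorname{id})\leq C|t|$, and has Jacobian $1+t$ a.e.\ on $I^{d-1}\times[0,\frac12]$ and $1-t$ a.e.\ on $I^{d-1}\times[\frac12,1]$.
\end{lemma}

Composing such mappings over the dyadic scales is the method of \cite{RY} and of Burago and Kleiner \cite{BK2}. For us it is essential that the derivative can be estimated pointwise, so that the maximum in $V_K$ stands outside the sum.

\begin{lemma}\label{l:flat}
If $V_K(\sigma)\leq\frac12$, then there is a $C$-Lipschitz homeomorphism $\Phi$ of $I^d$ which fixes $\partial I^d$ pointwise and satisfies $\jac(\Phi)=\sigma_K$ a.e.
\end{lemma}
\begin{proof}
We have $\sigma_0=1$, so $\frac12\leq\sigma_k\leq\frac32$ for $k\leq K$. On the two halves of a box of $\mathcal D_k$, where $k<K$, the ratio $\sigma_{k+1}/\sigma_k$ therefore takes values $1\pm t$ with $|t|\leq\frac12$. Transfer the mapping of Lemma~\ref{l:RY} affinely to each such box. This gives a Lipschitz homeomorphism $\Phi_k$ of $I^d$ which fixes the boundaries of the boxes of $\mathcal D_k$ and satisfies
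\[
\jac(\Phi_k)=\sigma_{k+1}/\sigma_k,\qquad\|D\Phi_k\|\leq1+C|\sigma_{k+1}-\sigma_k|\qquad\text{a.e.}
\]
Let $\Phi=\Phi_0\circ\dots\circ\Phi_{K-1}$. The Jacobians are positive, so preimages of null sets are null and the chain rule holds a.e. Both right hand sides above are constant on the boxes of $\mathcal D_{k+1}$, and these boxes are preserved by $\Phi_l$ for $l>k$. Hence, for a.e.\ $y$,
\[
\jac(\Phi)(y)=\prod_{k<K}\frac{\sigma_{k+1}(y)}{\sigma_k(y)}=\sigma_K(y),\qquad\|D\Phi(y)\|\leq\exp(CV_K(\sigma))\leq C.\qedhere
\]
\end{proof}

\paragraph{Wrapping a set around the torus.} Let $\mathcal H$ be the set of functions
\begin{equation}\label{eq:H}
H=\sum_{k=0}^{K-1}\pm a_k,\qquad a_k=\frac{\mathbf 1_{R_{k+1}(y)}}{\leb(R_{k+1}(y))}-\frac{\mathbf 1_{R_{k}(y)}}{\leb(R_{k}(y))},
\end{equation}
for all $y\in[0,1)^d$ and all choices of signs. Then $\#\mathcal H\leq4^K$ and $V_K(\sigma)=\max_{H\in\mathcal H}\int H\sigma$. Each $H$ is a translate of a singular integral kernel whose bounds do not depend on $K$. This leads to the next lemma, proved in Appendix~\ref{a:real}.

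\begin{lemma}\label{l:mgf}
Let $H\in\mathcal H$, let $u\colon\R^d\to[0,\beta]$ be measurable and $\Z^d$-periodic, and let $\xi$ be uniformly distributed in $I^d$. Then $X=\int H(z)u(z-\xi)\,dz$ satisfies
\[
\mathbb E\,e^{tX}\leq\exp\left(Ct^2\beta\int_{I^d}u\,d\leb\right)\qquad\text{for }0\leq t\leq c/\beta .
\]
\end{lemma}

\begin{prop}\label{p:wrap}
Let $E\subset\R^d$ be compact with $\leb(E)=1$ and let $K\in\N$. There is $g\colon\R^d\to\R^d$ with $\lip(g)\leq CK^{1/d}$ such that the pushforward of $\leb|_E$ under $x\mapsto g(x)\bmod\Z^d$ has a density $\sigma$ with $V_K(\sigma)\leq\frac12$.
\end{prop}
\begin{proof}
Let $\psi(x)=\max\{0,1-\dist(x,I^d)\}$ and let $\xi_j$, $j\in\Z^d$, be independent and uniformly distributed in $I^d$. For a parameter $L\geq1$ put
\[
g(x)=2\cdot3^d\sqrt d\,Lx+\sum_{j\in\Z^d}\psi(Lx-j)\,\xi_j .
\]
At most $3^d$ terms of the sum are non-zero at any point, so the sum is $3^d\sqrt d\,L$-Lipschitz. Thus $L|x-x'|\leq|g(x)-g(x')|\leq CL|x-x'|$ for all $x,x'$.

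Let $E^j=E\cap L^{-1}(j+[0,1)^d)$. The pushforward of $\leb|_{E^j}$ under $g$ has density at most $L^{-d}$ and is supported in a set of diameter at most $C$. Therefore the $\Z^d$-periodisation $\sigma^j$ of this density is bounded by $\beta:=CL^{-d}$. Also $\int_{I^d}\sigma^j=\leb(E^j)$ and $\sigma=\sum_j\sigma^j$.

Let $\Gamma$ be one of the $2^d$ cosets of $2\Z^d$ in $\Z^d$, and condition on all $\xi_j$ with $j\notin\Gamma$. For $j\in\Gamma$ and $x\in E^j$ we have $\psi(Lx-j)=1$, while $\psi(Lx-j')=0$ for every other $j'\in\Gamma$. So $g-\xi_j$ is now a fixed mapping on $E^j$, and $\sigma^j=u_j(\cdot-\xi_j)$ for a fixed function $u_j$. For $H\in\mathcal H$, the sum $X_{H,\Gamma}=\sum_{j\in\Gamma}\int H\sigma^j$ consequently has conditionally independent terms. Lemma~\ref{l:mgf} and $\sum_j\leb(E^j)=1$ give
\[
\mathbb E\exp(tX_{H,\Gamma})\leq\exp(Ct^2\beta),\qquad0\leq t\leq c/\beta .
\]
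We take for $t$ a small multiple of $1/\beta$ and apply Markov's inequality to get
\[
\mathbb P\bigl[X_{H,\Gamma}>2^{-d-1}\bigr]\leq\exp(-cL^d).
\]
There are at most $2^d4^K$ pairs $(H,\Gamma)$. If $L$ is a sufficiently large multiple of $K^{1/d}$, then with positive probability none of these events occurs. In that case $V_K(\sigma)\leq\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Take $g$ and $\sigma$ from Proposition~\ref{p:wrap} and $\Phi$ from Lemma~\ref{l:flat}. Since $\Phi$ fixes $\partial I^d$, the rule $\Phi(y+z)=\Phi(y)+z$, $z\in\Z^d$, extends it to a $C$-Lipschitz mapping of $\R^d$. Define $\pi\colon\R^d\to I^d$ by $\pi^{(i)}(y)=2\dist(y_i,\Z)$. This mapping is $2$-Lipschitz and periodic, and it pushes $\leb|_{I^d}$ forward to itself. We set $F=\pi\circ\Phi\circ g$.

Given a compact set $A\subseteq E$, let $A'$ be the closure of the union of those boxes of $\mathcal D_K$ which meet $g(A)+\Z^d$. Then
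\[
\leb(A)\leq\int_{A'}\sigma\,d\leb=\int_{A'}\sigma_K\,d\leb=\leb(\Phi(A'))\leq\leb(\pi(\Phi(A'))).
\]
As $\pi\circ\Phi$ is periodic and $C$-Lipschitz, the set $\pi(\Phi(A'))$ lies in $I^d\cap\overline B(F(A),Cs_K)$.
\end{proof}

\section{The Feige sequence.}\label{s:feige}

It remains to translate Theorems~\ref{thm:nonreal} and \ref{thm:real} to the lattice.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $S\subset\Z^d$ have $n^d$ elements. Let $F$ be given by Theorem~\ref{thm:real} for $E=\frac1n(S+I^d)$ and $K=d\lceil\log_2n\rceil$. Call $y\in[n]^d$ a neighbour of $x\in S$ if $|y-nF(x/n)|\leq\kappa_3K^{1/d}$.

Let $S'\subseteq S$ and $A=\frac1n(S'+I^d)$. The set $I^d\cap\overline B(F(A),C/n)$ has measure at least $\#S'/n^d$. So it meets at least $\#S'$ of the cubes $\frac1n(y-I^d)$, $y\in[n]^d$. If $\kappa_3$ is large enough, every such $y$ is a neighbour of a point of $S'$. By Hall's marriage theorem there is a bijection $f\colon S\to[n]^d$ sending each point to one of its neighbours. For distinct $x,x'\in S$ we have $|x-x'|\geq1$, and so
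\[
|f(x)-f(x')|\leq\lip(F)|x-x'|+2\kappa_3K^{1/d}\leq C(\log n)^{1/d}|x-x'| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Since $C_n\geq1$ for $n\geq2$, we may assume that $n$ is large. Choose an integer $M\geq c(\log n/\log\log n)^{1/3}$ for which Theorem~\ref{thm:nonreal} provides $E$ and $q$ with $q^{10d}\leq n$. Let $m$ be the largest multiple of $q$ with $\leb(E)m^d\leq n^d$. Then $n/2\leq m\leq2n$. The set
\[
S_0=\{z\in\Z^d\colon z+I^d\subseteq mE\}
\]
has $\leb(E)m^d$ elements. Enlarge it arbitrarily to a set $S\subset\Z^d$ with $n^d$ elements. By the maximality of $m$, at most $Cqm^{d-1}$ points are added.

Let $L=\kappa_4M^{1/d}$, where $\kappa_4\in(0,1)$ is small. As $n$ is large, $1\leq L\leq M$. Suppose that $f\colon S\to[n]^d$ is an $L$-Lipschitz bijection. Using Kirszbraun's theorem and the nearest point projection, extend it to an $L$-Lipschitz mapping $f\colon\R^d\to[1,n]^d$. We show that the $1$-Lipschitz mapping $F(x)=f(mx)/(Lm)$ satisfies (a) and (b) of Theorem~\ref{thm:nonreal}. Let $B=B(y,r)$ with $r\geq q^{-2}$, and note that $r\geq4\sqrt d/m$.

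If $z\in S_0$ and the cube $\frac1m(z+I^d)$ meets $F^{-1}(B)$, then $f(z)\in B(Lmy,2Lmr)$. Since $f$ is injective on $S$, there are at most $C(Lmr)^d$ such points $z$. Hence $\leb(E\cap F^{-1}(B))\leq CL^dr^d$, which gives (a) when $\kappa_4$ is small enough.

Suppose in addition that $y\in F(I^d)$ and $r\leq1/M$. The ball $B(Lmy,Lmr/2)$ has its centre in $[1,n]^d$ and its radius in $[2\sqrt d,n]$. So it contains at least $c(Lmr)^d$ points of $[n]^d$. Each of them is $f(z)$ for some $z\in S$. If $z\in S_0$, then $\frac1m(z+I^d)\subseteq E\cap F^{-1}(B)$. Therefore
\[
\leb(E\cap F^{-1}(B))\geq cL^dr^d-\frac{Cq}{m}\geq cr^d-Cq^{1-10d}\geq M^{-1}\leb(B),
\]
where the last step uses $r^d\geq q^{-2d}$ and $q\geq M$. This is (b).

We have reached a contradiction. Thus $C_n\geq L_S>\kappa_4M^{1/d}$, as required.
\end{proof}

The gap between the two exponents comes from \eqref{eq:q}. One factor $M$ there counts the levels of $G$, one the iterations of $G$, and one the layers of dust. Theorem~\ref{thm:real} shows that at least one such factor is necessary. We do not know whether either of the other two can be removed.

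\appendix
\section*{Appendices}

\section{Appendix to Section~\ref{s:sheets}: Sheets of Lipschitz mappings.}\label{a:sheets}

\begin{proof}[Proof of Lemma~\ref{l:null}]
By extension and mollification we may assume that $u$ and $v$ are smooth. Exchanging one co-ordinate function at a time, we write $(\jac(u)-\jac(v))\,dx$ as the sum over $i\in[m]$ of the forms
\[
\pm d\Bigl((u^{(i)}-v^{(i)})\,dv^{(1)}\wedge\dots\wedge dv^{(i-1)}\wedge du^{(i+1)}\wedge\dots\wedge du^{(m)}\Bigr).
\]
The boundary of $P$ has area at most $2mw^{m-1}$, so the estimate follows from Stokes' theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:bv}]
The set $\partial P$, and hence its image, can be covered by $C(w/h)^{d-1}$ balls of radius $h$. So $\leb(X)\leq Chw^{d-1}\leq C(h/w)^{1/d}w^d$. The function $u=\deg(F,\intr P,\cdot)$ is defined a.e.\ and is integrable. For a smooth, compactly supported vector field $\eta$, formula \eqref{eq:area} and Stokes' theorem, applied to mollifications of $F$, give
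\[
\left|\int u\operatorname{div}\eta\,d\leb\right|=\left|\int_P((\operatorname{div}\eta)\circ F)\jac(F)\,d\leb\right|\leq Cw^{d-1}\|\eta\|_\infty .
\]
Thus $u$ has total variation at most $Cw^{d-1}$. The Sobolev inequality for functions of bounded variation yields $\|u\|_{d/(d-1)}\leq Cw^{d-1}$. By H\"older's inequality, $\int_X|u|\leq Cw^{d-1}\leb(X)^{1/d}\leq C(h/w)^{1/d}w^d$.
\end{proof}

\section{Appendix to Section~\ref{s:holes}: Holes which cannot be closed without folding.}\label{a:holes}

\begin{proof}[Proof of Lemma~\ref{l:lines}]
Write $r=r_k$ and $w=w_k$. A $k$-line meeting a ball of radius $4dr$ contains two points of $(r/\Lambda)\Z^d$ within distance $Cr$ of the centre. So at most $C\Lambda^{2d}$ such lines meet the ball.

Each $k$-line has an integer direction vector of length at most $3\Lambda$, and linearly independent integer vectors span a parallelogram of area at least one. Hence distinct parallel $k$-lines are at distance at least $r/(3\Lambda^2)>\sqrt d\,w$, and the sine of the angle between non-parallel $k$-lines is at least $1/(9\Lambda^2)$. It follows that at most $C\Lambda^2$ cubes of one $k$-line meet cubes of another given $k$-line. The segment in (i) meets at least $\Lambda^{4d}/2$ cubes of its own line. At most $C\Lambda^{2d+2}\leq C\Lambda^{4d-2}$ of them meet cubes of other lines. This proves (i).

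For (ii) it suffices to consider a cube of side $r$. The fraction in question is at most $C\Lambda^{2d}(w/r)^{d-1}=C\Lambda^{6d-4d^2}\leq C\Lambda^{-4}$.
\end{proof}

\section{Appendix to Section~\ref{s:real}: Realisation by random mappings.}\label{a:real}

We use the Calder\'on--Zygmund theorem in the following form \cite[Theorem~5.3.3]{Gra}. Suppose that $H\in L^1(\R^d)$ and $y\in\R^d$ satisfy
\begin{equation}\label{eq:CZ}
\|\widehat H\|_\infty\leq A,\qquad\sup_{v\neq0}\int_{|z-y|\geq2|v|}|H(z-v)-H(z)|\,dz\leq A .
\end{equation}
Then convolution with $H$ has norm at most $CAl$ on $L^l(\R^d)$ for every $2\leq l<\infty$. The usual statement has $y=0$, and translating $H$ does not change the norm.

\begin{proof}[Proof of Lemma~\ref{l:mgf}]
Let $y$ and $a_k$ be as in \eqref{eq:H}. The function $a_k$ has integral zero, is supported in $B(y,Cs_k)$ and satisfies
\[
\|a_k\|_1=1,\qquad\|a_k(\cdot-v)-a_k\|_1\leq C|v|/s_k .
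\]
These facts give $|\widehat{a_k}(\zeta)|\leq C\min\{s_k|\zeta|,(s_k|\zeta|)^{-1}\}$. Summing over $k$ shows that $\|\widehat H\|_\infty\leq C$. Only the terms with $Cs_k\geq|v|$ contribute to the integral in \eqref{eq:CZ}, and their contributions $C|v|/s_k$ have a bounded sum. So \eqref{eq:CZ} holds with $A=C$.

We have $X=(H*\widetilde u)(\xi)$, where $\widetilde u(x)=u(-x)\mathbf 1_{[-1,1]^d}(x)$. With $\mu=\int_{I^d}u$ it follows that
\[
\mathbb E|X|^l\leq(Cl)^l\|\widetilde u\|_l^l\leq(Cl)^l\beta^{l-1}\mu,\qquad l\geq2 .
\]
Moreover $\mathbb EX=\mu\int H=0$. Using $l!\geq(l/e)^l$ we conclude that, for $0\leq t\leq c/\beta$,
\[
\mathbb E\,e^{tX}\leq1+\frac\mu\beta\sum_{l\geq2}(Ct\beta)^l\leq1+Ct^2\beta\mu\leq\exp(Ct^2\beta\mu).\qedhere
\]
\end{proof}

\end{document}
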